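\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}\newcommand{\fd}{\mathfrak d}
\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Mass}{Mass}

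\title{The average $2$-torsion in the class groups of\\ unit-monogenised fields of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the average size of the $2$-torsion subgroup of the class group over number fields of any fixed degree $n\ge3$ whose ring of integers is generated by a unit. For $n=3$, Shankar, Siad and Swaminathan bounded this average from above, and showed that their bounds are sharp if a certain tail estimate holds. We prove that estimate, in every degree, by combining Hecke's theorem on the different with a geometric sieve for symmetric matrices of fixed determinant.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The heuristics of Cohen--Lenstra \cite{CL}, as extended by Cohen--Martinet \cite{CM} and adjusted for roots of unity by Malle \cite{Ma}, predict how class groups are distributed in families of number fields. Few of the predicted averages are theorems. The classical ones are those of Davenport--Heilbronn \cite{DH}, for $3$-torsion in quadratic fields, and of Bhargava \cite{Bh1}, for $2$-torsion in cubic fields.

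Global conditions can change these averages. Bhargava--Hanke--Shankar \cite{BHS} found that monogenic cubic fields have more $2$-torsion than typical ones, and Siad \cite{Si1,Si2} studied monogenic fields of higher degree. Shankar--Siad--Swaminathan \cite{SSS} then required the generator to be a unit. For such cubic fields they proved upper bounds on the average $2$-torsion. They expected equality, and reduced it to a tail estimate \cite[Remark 5.5]{SSS}, which remains a hypothesis in the recent paper \cite{BSSS}.

In this paper we prove the tail estimate, and we compute the exact average in every degree $n\ge3$.

\subsection{Results on unit-monogenised fields}

A \emph{unit-monogenised field} is a pair $(K,\theta)$ with $\mathcal O_K=\Z[\theta]$ and $\theta\in\mathcal O_K^\times$. We identify it with the minimal polynomial $f=x^n+a_1x^{n-1}+\dots+a_n$ of $\theta$, and order by the \emph{balanced} or the \emph{weighted} height,
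\begin{equation}\label{heights}
\mathrm H_{\rm bal}=\max_{0<i<n}|a_i|,\qquad \mathrm H_{\rm wei}=\max_{0<i<n}|a_i|^{1/i}.
\end{equation}
We fix a signature $(r_1,r_2)$, and always assume that $r_1\ge2$ for the balanced height and $r_1\ge1$ for the weighted height. These are exactly the signatures that occur with positive proportion. We do not treat the others.

\begin{thm}\label{cubic}
The average size of $\Cl(K)[2]$ over unit-monogenised cubic fields is equal to
\begin{itemize}
\item[\rm(a)] $2+3/56$, for totally real fields ordered by balanced height;
\item[\rm(b)] $2+3/364$, for totally real fields ordered by weighted height;
\item[\rm(c)] $3+3/14$, for complex fields ordered by weighted height.
\end{itemize}
\end{thm}

These numbers are the upper bounds of \cite[Theorems 1 and 2]{SSS}. They are the first cases of a general formula.

\begin{thm}\label{odd}
Let $n=2m+1\ge3$. The average size of $\Cl(K)[2]$ over unit-monogenised fields of degree $n$ and signature $(r_1,r_2)$ is equal to
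\[
1+2^{3-r_1-r_2}+\fd_\infty\cdot\frac{7(2^n+1)}{3\cdot2^m(6\cdot8^m+1)},
\]
where $\fd_\infty$ is the limiting proportion of these fields in which $\theta$ or $-\theta$ is totally positive.
\end{thm}

For example, quintic fields with one real place have average $2+1/20$.

\subsection{Results on more general families}

We now allow even degrees and local conditions. Fix $\nu=\pm1$, and let $U$ be the affine space of monic polynomials $f$ of degree $n$ whose root $\theta$ has norm $\nu$. Call $f\in U(\Z_p)$ \emph{maximal} if it is separable and $\Z_p[\theta]$ is the maximal order of $K_p=\Q_p[x]/(f)$. For each $p$, choose a nonempty open and closed set $\Sigma_p\subset U(\Z_p)$ of maximal polynomials. For large $p$, we require $\Sigma_p$ to contain every $f$ with $p^2\nmid\Disc f$. The irreducible $f\in U(\Z)$ that have $r_1$ real roots and lie in every $\Sigma_p$ form an \emph{acceptable family} $\Sigma$.

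Call $p$ \emph{evenly ramified} if every ramification index of $K_p$ is even, and let $\rho_p$ be the proportion of $\Sigma_p$ for which this happens. For a squarefree integer $c$ and $j\in\{0,1\}$, let $\fd_p(c\theta^j)$ be the proportion of $\Sigma_p$ for which $K_p(\sqrt{c\theta^j})/K_p$ is unramified. Let $\fd_\infty(c\theta^j)$ be the limiting proportion, by volume, of $f\in U(\R)$ with $r_1$ real roots and height less than $X$ for which $c\theta^j$ is totally positive.

\begin{thm}\label{main}
Let $n\ge3$. The average size of $\Cl(K)[2]$ over an acceptable family is equal to
\[
\sum_{c,\,j}\ \prod_{v\le\infty}\fd_v(c\theta^j)\ +\ 2^{3-r_1-r_2}\prod_p(1+\rho_p).
\]
\end{thm}

The first term is the average number of unramified extensions of the form $K(\sqrt{c\theta^j})$, the trivial one included. For odd $p$, the factor $\fd_p(c\theta^j)$ is $1$ if $p\nmid c$ and $\rho_p$ if $p\mid c$. Both terms converge, since $\rho_p=O(p^{-2})$. The $\rho_p$ vanish in odd degree; in even degree they express genus theory, as in \cite{Si2}.

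Our main tool is the following tail estimate. The terms \emph{generic} and \emph{density} are defined in \S\ref{s:param}.

\begin{thm}\label{tail}
Fix $n\ge3$, nonzero integers $a$ and $d$, and one of the two heights. Consider pairs $(A,B)$ of integral symmetric $n\times n$ matrices with $\det A=a$ and $\det B=d$, and put $F=\det(xA-yB)$. The density of generic $\SL_n(\Z)$-orbits for which $p^2\mid\Disc F$ for some prime $p>M$ tends to $0$ as $M\to\infty$. The same holds for the density of such integral binary forms $F$ with outer coefficients $a$ and $(-1)^nd$.
\end{thm}

For $n=3$ this is the estimate needed in \cite[Remark 5.5]{SSS}. Together with the local computations of that paper, it gives:

\begin{cor}\label{corSSS}
The upper bounds of \cite[Theorems 3, 4 and 5]{SSS}, for cubic fields defined by forms with arbitrary fixed outer coefficients, are the exact averages.
\end{cor}

\subsection{Discussion of the proof}

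As in \cite{SSS}, we parametrise $2$-torsion by orbits of pairs of symmetric matrices with fixed determinants. We count these orbits by Bhargava's averaging method, with the point counts supplied by homogeneous dynamics.

The obstacle to a lower bound is the set of orbits whose polynomial $f$ is not maximal at some large prime $p$. For a typical orbit this is a condition modulo $p^2$, and we do not count such orbits directly. Their number, for a given $f$, is controlled by the $2$-Selmer group of $K$. By Hecke's theorem that the different is a square in the class group, $K$ carries comparably many unimodular lattices that are modules over the \emph{maximal} order. (They correspond to the spin structures of Siad and Venkatesh described in \cite[\S1.3]{SSS}.) On such a lattice, $\theta$ fails to be cyclic modulo $p$. This is a condition of codimension two modulo $p$, so a geometric sieve applies.

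The principle of trading a condition modulo $p^2$ for one modulo $p$ is from \cite{Bh2}, where the trade is made by a change of variables. The geometric sieve is due to Ekedahl and Poonen \cite{Ek,Po} for affine space, and to Cao--Huang \cite{CH} for affine quadrics. We prove the version we need in \S\ref{s:sieve}.

In general degree we must also cut off the cusp. For this we count matrices of fixed determinant in skewed boxes, one Bruhat cell at a time. Earlier bounds in skewed boxes, organised by the vanishing of leading principal minors, are in \cite[Theorem 4.8]{SSS} for $n=3$ and in Tang \cite{Ta} for general $n$. Finally, we evaluate the local masses for all $n$ at once, using Poisson summation and the Weil index. Our arguments give no rate of convergence.

\section{Orbit parametrisations}\label{s:param}

\subsection{Pairs of symmetric matrices}

Let $V$ be the space of symmetric $n\times n$ matrices, let $V_d\subset V$ be the locus of determinant $d$, and put $W_{a,d}=V_a\times V_d$. The group $G=\SL_n$ acts by $g\cdot A=gAg^t$, and we write $\Gamma=G(\Z)$. To a pair $(A,B)$ we attach the form $F=\det(xA-yB)=\sum a_ix^{n-i}y^i$, the $A$-self-adjoint operator $T=A^{-1}B$, and the characteristic polynomial $f$ of $T$. The heights of $F$ and of the pair are defined by \eqref{heights}. Put $D=n(n-1)/2$ and
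\[
(Y_1,Y_2,\kappa)=(X^{1/n},X^{1/n},n-1)\ \text{ for }\mathrm H_{\rm bal},\qquad (Y_1,Y_2,\kappa)=(1,X,D)\ \text{ for }\mathrm H_{\rm wei}.
\]
Height less than $X$ means $|a_i|<Y_1^{n-i}Y_2^i$ for $0<i<n$, and there are $\asymp X^\kappa=(Y_1Y_2)^D$ such forms. The \emph{density} of a collection of forms or orbits, which may depend on $X$, is the $\limsup$ of $X^{-\kappa}$ times the number of its members of height less than $X$. Implied constants may depend on $n$, $a$ and $d$.

Let $f$ be monic and separable over a field $k$ of characteristic not $2$, with $f(0)\ne0$. Let $K=k[x]/(f)=k[\theta]$. For $\delta\in K^\times$ put $A_\delta(x,y)=\Tr(\delta xy/f'(\theta))$. By Euler's formula, $\Tr(\theta^i/f'(\theta))$ is $0$ for $0\le i\le n-2$ and is $1$ for $i=n-1$. The following lemma is the monic case of Wood's parametrisation \cite{Wo}.

\begin{lemma}\label{param}
{\rm(a)} A pair over $k$ with polynomial $f$ is $\GL_n(k)$-equivalent to $(A_\delta,A_{\delta\theta})$ for a unique $\delta\in K^\times/K^{\times2}$. Its stabiliser is $\mu_2(K)$, and $\det A_\delta\equiv(-1)^D\Nm\delta$ modulo squares.

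{\rm(b)} Suppose that $R=\Z[\theta]$ or $\Z_p[\theta]$ is a maximal order. Then $K$ contains an $R$-lattice on which $A_\delta$ is unimodular if and only if $(\delta)$ is the square of an ideal. This lattice is unique.
\end{lemma}

\begin{proof}
The operator $T$ makes $k^n$ a free $K$-module of rank one, and the forms on $K$ for which $\theta$ is self-adjoint are the $A_\delta$. In (b), the dual of an ideal $I$ is $(\delta I)^{-1}$.
\end{proof}

For a number field $K$, let $\Sel(K)\subset K^\times/K^{\times2}$ be the group of classes with even valuation at every prime. Then
\begin{equation}\label{sel}
\#\Sel(K)=2^{r_1+r_2}\,\#\Cl(K)[2].
\end{equation}
If $f\in U(\Z)$ is irreducible and maximal, each element of $\Sel(K)$ gives one $\GL_n(\Z)$-orbit in $W_{1,\nu}(\Z)\cup W_{-1,-\nu}(\Z)$, with stabiliser $\pm1$. It therefore has total weight $1$ when $\Gamma$-orbits are weighted by the inverse size of their stabilisers.

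\subsection{Generic orbits}

A rational pair is \emph{generic} if $f$ is irreducible and $\delta\notin\Q^\times\theta^{\Z}K^{\times2}$. For $n=3$ the two excluded orbits are the distinguished and $\Delta$-distinguished orbits of \cite{SSS}. The next lemma extends the description of distinguished orbits in \cite{BG}.

\begin{lemma}\label{generic}
Let $(A,B)$ be generic. Then the following rational subspaces do not exist:
\begin{itemize}
\item[\rm(a)] nonzero subspaces $P,Q$ with $\dim P+\dim Q=n$ and $A(P,Q)=B(P,Q)=0$;
\item[\rm(b)] if $n=2m+1$, an $m$-space on which both forms vanish, or an $(m+1)$-space on which both have rank $1$;
\item[\rm(c)] if $n=2m$, an $m$-space on which one form vanishes and the other has rank at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) we would have $TP\subset P$. Now let $Q$ be an $m$-space as in (b) or (c). Then $\dim(Q+TQ)\le m+1$. In the chain $Q_0=Q$, $Q_{i+1}=Q_i\cap T^{-1}Q_i$, each step therefore has codimension at most one. Hence $Q$ contains $v,Tv,\dots,T^{m-1}v$ for some $v\ne0$. The vanishing hypotheses give $\Tr(\delta\theta^jv^2\theta^i/f'(\theta))=0$ for $0\le i\le n-2$, with $j=0$ or $j=1$. By Euler's formula $\delta\theta^jv^2\in\Q$, a contradiction.

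Finally, let $Q$ be an $(m+1)$-space as in (b), and let $P$ be the radical of $B|_Q$. Then $TP=Q^{\perp_A}$ is the radical of $A|_Q$. So the generic pair $(AT,AT^2)$ vanishes on the $m$-space $P$, which we have just excluded.
\end{proof}

Let $Z\subset W_{a,d}$ be the closed locus where $T$ is not cyclic or $f$ has at most $n-2$ distinct roots.

\begin{lemma}\label{codim}
For fixed $A$, the map $B\mapsto f$ is smooth wherever $T$ is cyclic, and $Z$ has codimension at least two in $V_d$. For large $p$ and any $A\in V_a(\Z_p)$, a proportion $O(p^{-2})$ of $B\in V_d(\Z_p)$ have $p^2\mid\Disc F$. The same bound holds among forms $F$ with fixed outer coefficients.
\end{lemma}

\begin{proof}
If $T$ is cyclic, the differentials $\Tr(T^i\,dT)$ for $0\le i<n$ are independent, which gives smoothness. If $T$ is not cyclic, some $B-rA$ has corank at least two, and this defines a locus of codimension two in $V$. So for fixed $A$ the conditions defining $Z$ cut out a cone of codimension at least two in $V$, and this cone meets $V_d$ properly.

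Suppose that $f\bmod p$ has exactly $n-1$ distinct roots, with double root $r$. Then $r\ne0$, and the differential of the discriminant is a nonzero multiple of $\dot f\mapsto\dot f(r)$. It does not vanish on the hyperplane $\dot f(0)=0$. Hence $\Disc F=0$ is smooth outside $Z$, and the bounds follow from Hensel's lemma.
\end{proof}

\section{Counting integral points on symmetric varieties}

\subsection{Equidistribution}

Let $dB=\bigwedge_{i\le j} dB_{ij}/d(\det)$ be the invariant volume form on $V_d$. Let $\epsilon_v(B)=\prod_{i<j}(b_i,b_j)_v$ be the Hasse invariant of $B\simeq\langle b_1,\dots,b_n\rangle$ at $v$, and put $\epsilon(B)=\prod_v\epsilon_v(B_v)$ for an adelic point $B$. We write $\|\cdot\|$ for the operator norm. We shall use the following known results.

\begin{theorem}\label{known}
Let $\Phi\in C_c(V(\R))$, and let $\phi$ be locally constant on $V_d(\widehat\Z)$. There are constants $c,\eta_0>0$ such that the following hold, with integrals $dB$ taken over $V_d(\R)\times V_d(\widehat\Z)$.
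\begin{itemize}
\item[\rm(a)] $\sum_{B\in V_d(\Z)}\Phi(B/Y)\phi(B)=\int(1+\epsilon(B))\Phi(B/Y)\phi(B)\,dB+o(Y^D)$.
\item[\rm(b)] For $g\in G(\R)$, the number of $B\in V_d(\Z)$ with $\|g^{-1}\cdot B\|\le Y$ is $\ll Y^D+\|g\|^cY^{D-\eta_0}$.
\item[\rm(c)] For $p\nmid2d$, each class in $V_d(\Z/p^2\Z)$ contains $\ll Y^D/\#V_d(\Z/p^2\Z)+p^cY^{D-\eta_0}$ points $B\in V_d(\Z)$ with $\|B\|\le Y$.
\item[\rm(d)] If $\phi$ is $G(\widehat\Z)$-invariant, the mean of $\sum_{B\in V_d(\Z)}\Phi(g^{-1}\cdot B)\phi(B)$ over $g\in\Gamma\backslash G(\R)$ is $\int(1+\epsilon)\Phi\phi\,dB$.
\end{itemize}
\end{theorem}

Part (d) is Siegel's mass formula. Parts (a) and (b) come from Eskin--McMullen \cite{EM} and Benoist--Oh \cite{BO}, in the form of \cite[Theorem 3.1 and Corollary 3.5]{SSS}. The constant in (a) is evaluated by the mass formula, as in \cite{BR}. Part (c) follows from Browning--Gorodnik \cite[Theorem 2.1]{BrG}, because $\Gamma$ acts transitively on $V_d(\Z/p^2\Z)$.

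Writing $dB$ in terms of eigenvalues shows that $Y^{-D}dB$, pushed forward by $B\mapsto B/Y$, converges weakly to the measure $\mu$ on matrices of rank $n-1$ given by the same differential form. This measure is rotation invariant and finite on bounded sets. By (a), every compact $\mathcal K\subset V(\R)$ satisfies
\begin{equation}\label{cone}
\limsup_{Y\to\infty}Y^{-D}\,\#\bigl(V_d(\Z)\cap Y\mathcal K\bigr)\ll\mu(\mathcal K).
\end{equation}

\subsection{Counting in skewed boxes}

Let $N$ be the group of lower triangular unipotent matrices. By Gaussian elimination, an invertible symmetric $B$ lies in $N\cdot\Pi$ for a unique symmetric monomial matrix $\Pi$. The support of $\Pi$ is the graph of an involution $w$ of $\{1,\dots,n\}$, which we call the \emph{type} of $B$. The upper left $k\times l$ block of $B$ has rank $\#\{i\le k:w(i)\le l\}$, and $\prod_{i\le k}\Pi_{i,w(i)}$ is a minor of $B$ up to sign. We call the cycles of $w$ of length two \emph{arcs}. Let $\cF(w)$ be the set of unordered pairs $\{i,j\}$, allowing $i=j$, such that $w(i)<j$ or $w(j)<i$.

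\begin{proposition}\label{skew}
Let $x_1\le\dots\le x_n$. The number of $B\in V_d(\Z)$ of type $w$ with $|B_{ij}|\le e^{x_i+x_j}$ for all $i,j$ is zero unless $x_i+x_{w(i)}\ge0$ for all $i$. In that case it is
\[
\ll(2+x_n)^{O(1)}\prod_{\{i,j\}\in\cF(w)}e^{x_i+x_j}.
\]
\end{proposition}

\begin{proof}
The first claim holds because the upper left $i\times w(i)$ block is nonzero.

\smallskip\noindent\textbf{Step 1: coordinates.} We claim that the entries $z=(B_{ij})_{\{i,j\}\in\cF(w)}$ identify $N\cdot\Pi$ with affine space. Let $j=w(n)$, and let $B'$ be obtained by deleting the rows and columns numbered $j$ and $n$. Its type $w'$ is the restriction of $w$. Expanding $u\Pi u^t$ gives the following description.
\begin{itemize}
\item If $j=n$, the entries $B_{in}$ with $i<n$ are arbitrary, and $B_{nn}$ is determined by $\Pi_{nn}=\det B/\det B'$.
\item If $j<n$, then $B_{ij}=(B'y)_i$ for $i\ne j,n$ and $B_{jj}=y^tB'y$, where $y$ is an arbitrary vector supported on $[1,j-1]$. The entries $B_{in}$ with $i\ne j$ are arbitrary, and $B_{jn}=\Pi_{jn}+\sum y_iB_{in}$. The linear map $y\mapsto(B_{ij})_{w(i)<j}$ has determinant $\Delta=\pm\prod_{i<j}\Pi_{i,w(i)}$, which is a minor of $B'$.
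\end{itemize}
The claim follows by induction. The form $dz$ is $N$-invariant, since $N$ has no characters.

\smallskip\noindent\textbf{Step 2: unfolding.} Let $\mu_p(\Pi)\le1$ be the measure of the set of $z\in\Z_p^{\cF(w)}$ for which $B$ is integral. Since the $x_i$ increase, elements of $N(\R)$ with entries in $[0,1]$ map our box into its dilate by $n^2$. So the number of integral points of $N\cdot\Pi$ in the box is at most the average, over $N(\R)/N(\Z)$, of the number in the dilated box. Unfold this average adelically. Unipotent groups have Tamagawa number one, so the average is
\begin{equation}\label{unfold}
\ll\prod_{\{i,j\}\in\cF(w)}e^{x_i+x_j}\cdot\prod_p\mu_p(\Pi).
\end{equation}

\smallskip\noindent\textbf{Step 3: a local integral.} Write $|\cdot|=|\cdot|_p$. Let $d^\times\Pi=\prod_C d\Pi_C/|\Pi_C|$, with one factor for each cycle $C$ of $w$. We claim that
\[
J_w:=\int|\det\Pi|\,\mu_p(\Pi)\,d^\times\Pi\le(1-1/p)^{-n^2}.
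\]
If $j=n$, integrating over the last column gives $J_w=J_{w'}$. Let $j<n$. The last column then contributes
\[
\int_{\Z_p^n}\Bigl|B_{jn}-\sum y_iB_{in}\Bigr|\le\max(1,|y_1|,\dots,|y_{j-1}|).
\]
The remaining integrality conditions say that $B'$ is integral on $\Z_p^{n-2}+\Z_py$. A triangular basis of this lattice gives $B'=g\cdot B''$, where $B''$ is integral of type $w'$. Here $g$ is lower triangular with diagonal $(t_1,\dots,t_{j-1},1,\dots,1)$, and $\prod_{k\ge i}|t_k|^{-1}=\max(1,|y_i|,\dots,|y_{j-1}|)$. We collect the resulting factors.
\begin{itemize}
\item The last column contributes at most $\prod|t_i|^{-1}$, and the Jacobian satisfies $|\Delta|\le\prod|t_i|$.
\item We have $|\det B'|=|\det B''|\prod|t_i|^2$.
\item Each $i<j$ lies in at least $i-1$ pairs of $\cF(w')$, namely $\{i,w(k)\}$ for $k<i$. So $g$ multiplies the measure $dz\,d^\times\Pi$ by at most $\prod|t_i|^{i-1}$.
\item The set of $y$ giving prescribed values $|t_i|$ has volume at most $\prod|t_i|^{-i}$.
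\end{itemize}
The product of these factors is $\prod|t_i|$. Summing over the valuations of the $t_i$ gives $J_w\le(1-1/p)^{-n}J_{w'}$, and the claim follows.

\smallskip\noindent\textbf{Step 4: summing over $\Pi$.} If all $\Pi_C$ are units, then $\mu_p(\Pi)=1$ by Step 1. These $\Pi$ contribute at least $(1-1/p)^n$ to $J_w$, so all the others contribute $O(1/p)$. The function $\mu_p$ is invariant under diagonal unit matrices, whose orbits have measure at least $8^{-n}$. Now take the maximum of $\mu_p(\Pi)$ over those $\Pi$ with $\det\Pi=d$ and a given vector of valuations. The sum of these maxima over nonzero valuation vectors is therefore $O(1/p)$.

A rational $\Pi$ is determined up to signs by its valuations. Each $\Pi_C$ is a quotient of minors of $B$, so only primes $p\le n!\,e^{2nx_n}$ occur. Hence $\sum_\Pi\prod_p\mu_p(\Pi)\ll(2+x_n)^{O(1)}$ by Mertens' theorem, and \eqref{unfold} finishes the proof.
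\end{proof}

\subsection{A geometric sieve}\label{s:sieve}

\begin{proposition}\label{sieve}
Let $\mathcal X$ be $V_d$ or $V_a\times V_d$, and let $r$ be the number of factors. Let $\mathcal Z\subset\mathcal X$ be a closed subscheme whose generic fibre has codimension at least two, and let $\eta>0$. The number of $x\in\mathcal X(\Z)$ with $\|x\|\le Y$ that reduce into $\mathcal Z$ modulo some prime $p>Y^\eta$ is $o(Y^{rD})$.
\end{proposition}

\begin{proof}
Call such points \emph{bad}. Only $\mathcal Z_\Q$ matters. We use induction on its dimension, and may assume that it is nonempty and irreducible. One of the $r$ copies of $G$ does not preserve it; call the corresponding coordinate $B$. Transvections generate $G$. So for $\bw$ outside a proper subvariety of $\PP^{n-1}$, some $1+\bv\bw^t$ with $\bv\perp\bw$ does not preserve $\mathcal Z_\Q$. Fix a large integer $h$. We shall move most points along unipotent segments of length $h$ that stay in a ball of radius $O(Y)$.

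\smallskip\noindent\textbf{Step 1: choosing directions.} Give $\PP^{n-1}(\R)$ the metric $\sin\angle$. Call a closed ball $b$ of radius $\rho$ \emph{admissible} if it has centre $\bw\in\Z^n$ and there is an integral $\bv\perp\bw$ such that $h|\bv||\bw|\rho\le1/2$ and $u_b=1+\bv\bw^t$ does not preserve $\mathcal Z_\Q$. We claim that almost every line $\ell$ lies in arbitrarily small admissible balls.

Let $g_s$ act by $e^{-(n-1)s}$ on $\ell$ and by $e^s$ on $\ell^\perp$. For almost every $\ell$, the trajectory $(g_s\Z^n)_{s>0}$ is dense in the space of unimodular lattices. Indeed, the diagonal flow is ergodic, and density of the forward orbit is invariant under its non-expanding parabolic subgroup. Take large $s$ for which $g_s\Z^n$ is close to $\mathrm{diag}(\eps^{n-1},\eps^{-1},\dots,\eps^{-1})\Z^n$. We obtain $\bw\in\Z^n$ and a basis $\bv_2,\dots,\bv_n$ of $\Z^n\cap\bw^\perp$ with $|g_s\bw|\le2\eps^{n-1}$ and $|g_s^{-1}\bv_i|\le2\eps$. Thus
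\[
|\bw|\sin\angle(\bw,\ell)\le2\eps^{n-1}e^{-s},\qquad|\bv_i|\le2\eps e^s.
\]
As $s\to\infty$ the direction of $\bw$ tends to $\ell$. So for almost every $\ell$ and large such $s$, some $1+\bv_i\bw^t$ does not preserve $\mathcal Z_\Q$. Taking $\eps$ small proves the claim. By Vitali's theorem, finitely many disjoint admissible balls cover all of $\PP^{n-1}(\R)$ except a set of measure at most $1/h$.

\smallskip\noindent\textbf{Step 2: the segments stay bounded.} For each chosen ball $b$, let $\mathcal U_b\subset V(\R)$ be the open set of $y$ with $\|y\|<2$ that have a single eigenvalue of least absolute value, with eigenline in the interior of $b$. By \eqref{cone}, the sets $Y\mathcal U_b$ contain the coordinate $B$ of all but $O(Y^{rD}/h)$ points of norm at most $Y$.

Let $y\in\overline{\mathcal U_b}$ have rank $n-1$, with unit kernel vector $e$, and let $1\le\xi\le h$. The kernel of $u_b^\xi\cdot y$ is spanned by $e-\xi(\bv\cdot e)\bw$. Since $|\bv\cdot e|\le|\bv|\rho$, it lies in the doubled ball $2b$. The operator $u_b^\xi$ has norm at most $3/2$ on $e^\perp$, so $\|u_b^\xi\cdot y\|\le5$. By \eqref{cone} and rotation invariance, for large $Y$ there are $O(\Vol(b)Y^{rD})$ points $u_b^\xi x$ with $1\le\xi\le h$, $\|x\|\le Y$ and $B\in Y\mathcal U_b$. The constant is independent of $h$ and $b$.

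\smallskip\noindent\textbf{Step 3: few bad points on a segment.} Fix $b$. The varieties $\mathcal Z_\xi=u_b^\xi\mathcal Z_\Q$ are distinct. Polynomials of degree at most $k$ span a space of dimension $\gg k^{\dim\mathcal X}$ on $\mathcal X_\Q$, and of dimension $\ll k^{\dim\mathcal X-2}$ on each $\mathcal Z_\xi$. So some integral polynomial $P$ of degree $O(\sqrt h)$ vanishes on $\mathcal Z_1,\dots,\mathcal Z_h$ but not on $\mathcal X_\Q$.

Each bad $x$ with $B\in Y\mathcal U_b$ gives $h$ pairs $(x',\xi)$, where $x'=u_b^\xi x$ reduces into $\mathcal Z_\xi$ modulo a prime $p>Y^\eta$. Discard those $x'$ with $P(x')=0$; there are $o(Y^{rD})$ of them, by Theorem \ref{known}(a) applied modulo a large prime. Discard also those that reduce into some $\mathcal Z_\xi\cap\mathcal Z_{\xi'}$, with $\xi\ne\xi'$, modulo a prime $p>Y^\eta$; there are $o(Y^{rD})$ of them, by induction. For the remaining $x'$, different values of $\xi$ give different prime factors of $P(x')$ exceeding $Y^\eta$. So each $x'$ occurs in $O(\sqrt h/\eta)$ pairs once $Y$ is large.

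By Step 2, the ball $b$ accounts for $O(\eta^{-1}h^{-1/2}\Vol(b)Y^{rD})$ bad points. Sum over $b$, and let $h\to\infty$.
\end{proof}

\section{Counting integral orbits on pairs with fixed determinants}

For $f$ separable, $i,j\in\{0,1\}$ and a place $v$, define the \emph{local mass}
\[
m_v^{ij}(f)=\sum_{(A,B)}\frac{\epsilon_v(A)^i\epsilon_v(B)^j}{\#\mathrm{Stab}_{G(\Z_v)}(A,B)}.
\]
The sum is over $G(\Z_v)$-orbits in $W_{a,d}(\Z_v)$ with polynomial $f$, where $\Z_\infty=\R$. Let $\Sigma_{\infty,X}$ be the set of $f\in U(\R)$ with $r_1$ real roots and height less than $X$. The goal of this section is the following count.

\begin{theorem}\label{count}
Let $a=\pm1$ and $d=a\nu$. Let $\phi_p$ be a locally constant function on $U(\Z_p)$, equal to $1$ for almost all $p$. Weight each generic $\Gamma$-orbit in $W_{a,d}(\Z)$ by $\prod_p\phi_p(f)/\#\mathrm{Stab}$. The total weight of those with $f\in\Sigma_{\infty,X}$ is
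\[
\sum_{i,j\in\{0,1\}}\int_{\Sigma_{\infty,X}}m^{ij}_\infty(f)\,df\ \prod_p\int_{U(\Z_p)}\phi_p(f)\,m^{ij}_p(f)\,df+o(X^\kappa).
\]
\end{theorem}

\subsection{Cutting off the cusp}

In this subsection $a$ and $d$ are arbitrary nonzero integers. Let $\cB_C$ be the set of real pairs with $\|A\|\le CY_1$ and $\|B\|\le CY_2$.

\begin{proposition}\label{cusp}
For all $C,\eps>0$ there is a compact $\Omega\subset\Gamma\backslash G(\R)$ such that, for large $X$,
\[
\int_{g\notin\Omega}\#\{\text{generic }x\in W_{a,d}(\Z)\cap g\cdot\cB_C\}\,dg\le\eps X^\kappa.
\]
\end{proposition}

Take $g$ in a Siegel set with respect to $N$. After a bounded modification, its diagonal part is $\mathrm{diag}(e^{\tau_i})$ with $\tau_1\le\dots\le\tau_n$ and $\sum\tau_i=0$. Haar measure has density $\asymp\exp(-\sum_{i<j}(\tau_j-\tau_i))$. Pairs in $g\cdot\cB_C$ satisfy $|A_{ij}|\le e^{x_i+x_j}$ and $|B_{ij}|\le e^{y_i+y_j}$, where
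\[
x_i=\tau_i+\tfrac12\log(C'Y_1),\qquad y_i=\tau_i+\tfrac12\log(C'Y_2).
\]
For an involution $w$, define the linear form
\[
e_w(x)=\sum_{i<w(i)}(x_{w(i)}-x_i)-\sum_{\substack{i<j<w(i)\\ i<w(j)}}(x_i+x_j)-\frac12\sum_{i<j}(x_j-x_i).
\]
The pairs outside $\cF(w)$ are the pairs $\{i,w(i)\}$, the pairs $\{i,i\}$ with $i<w(i)$, and the pairs in the second sum above. Hence
\[
\sum_{\{i,j\}\in\cF(w)}(x_i+x_j)=(n-1)\sum_i x_i+e_w(x)+\frac12\sum_{i<j}(x_j-x_i).
\]
By Proposition \ref{skew}, the number of integral pairs of types $(w,w')$ in $g\cdot\cB_C$, multiplied by the Haar density, is
\begin{equation}\label{integrand}
\ll X^\kappa(2+y_n)^{O(1)}\exp\bigl(e_w(x)+e_{w'}(y)\bigr).
\end{equation}

\begin{lemma}\label{ineq}
If one of these pairs is generic, then $e_w(x)+e_{w'}(y)\le-c(\tau_n-\tau_1)+O(1)$, where $c>0$ depends only on $n$.
\end{lemma}

Let $P_k$ be the span of the first $k$ basis vectors. We use throughout that $x_i+x_{w(i)}\ge0$ and $y_i+y_{w'(i)}\ge0$.

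\begin{proof}[Proof for the balanced height]
Here $x=y$. For $s>0$, let $x_i^s$ be $1$, $0$ or $-1$ according as $x_i>s$, $|x_i|\le s$ or $x_i<-s$. Then $x=\int_0^\infty x^s\,ds$. Both involutions send the entries $-1$ of $x^s$ to entries $1$. So $x^s$ has $k$ entries $-1$, then $z$ entries $0$, then $k+q$ entries $1$, with $q\ge0$. Let $h,h'\le\min(z,q)$ be the numbers of arcs of $w,w'$ that join a $0$ to a $1$. The ranks of $A$ and $B$ on $P_{k+z}$ are $z-h$ and $z-h'$.

The first sum in $e_w(x^s)$ equals $2k+h$. The second includes every pair with entries $(-1,-1)$ or $(-1,0)$, and its other terms are nonnegative. The last term is $-k(k+q)-z(2k+q)/2$. Therefore
\[
e_w(x^s)+e_{w'}(x^s)\le2k(1-q)+h+h'-zq.
\]
The right side is $0$ if $x^s$ is constant. Otherwise it is at most $-1$, except in the following cases.
\begin{itemize}
\item $q=0$. Then $k\ge1$, and both forms vanish on $P_k\times P_{n-k}$.
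\item $q=1$, $z\le2$ and $h+h'\ge z$. For $z=0$, $1$ or $2$, the space $P_{k+z}$ is then of a kind listed in Lemma \ref{generic}(b) or (c).
\item $q=2$, $k=0$ and $h=h'=z\in\{1,2\}$. Then $n=z+2$, and both forms vanish on $P_z$.
\end{itemize}
Lemma \ref{generic} excludes them all. The set of $s$ with $x^s$ nonconstant has measure at least $(x_n-x_1)/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof for the weighted height]
We first show that, with $u_i=x_i+x_{w(i)}\ge0$,
\begin{equation}\label{shiftfree}
4e_w(x)\le\sum_i|x_i-x_{w(i)}|-\sum_{i<j}|u_i-u_j|.
\end{equation}
The terms involving a single cycle agree on the two sides. Two distinct cycles $C,C'$, on which $u_i$ takes the values $u,u'$, contribute the following to $-4e_w(x)$:
\begin{itemize}
\item $|C||C'|\,|u-u'|$, if the intervals they span are disjoint;
\item $|C||C'|\max(u,u')$, if they cross;
\item $|C||C'|(u+u')$, if they are nested.
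\end{itemize}
This proves \eqref{shiftfree}. The same inequality holds for $e_{w'}(y)$. In both, the right side is unchanged when $x$ or $y$ is replaced by $\tau$.

Since $Y_1=1$, the numbers $\tau_i+\tau_{w(i)}$ are bounded below and have sum zero. So they are bounded, and hence so are the $\tau_i+\tau_{n+1-i}$. Symmetrise $\tau$, and then close up all gaps below a suitable constant. We obtain a nondecreasing $\sigma=\tau+O(1)$ with $\sigma_{n+1-i}=-\sigma_i$ and
\begin{equation}\label{gaps}
A(P_k,P_{n-k})=0\quad\text{whenever }\sigma_k<\sigma_{k+1}.
\end{equation}
From now on put $u_i=\sigma_i+\sigma_{w'(i)}$. By \eqref{shiftfree}, we have $4(e_w(x)+e_{w'}(y))\le O(1)-\Psi(\sigma)$, where
\[
\Psi(\sigma)=\sum_{i<j}|u_i-u_j|-\sum_ig_i,\qquad g_i=|\sigma_i|+|\sigma_{w'(i)}|+|\sigma_i-\sigma_{w'(i)}|.
\]
The function $\Psi$ is continuous and homogeneous, and there are finitely many possible cones of $\sigma$. By compactness, it suffices to show that $\Psi(\sigma)>0$ for every nonzero symmetric nondecreasing $\sigma$ satisfying \eqref{gaps}.

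Let $I^+$, $I^-$, $I^0$ be the sets of $i$ for which $u_i$ is positive, negative, zero. Let $J_i$ be the closed interval with endpoints $\sigma_i$ and $-\sigma_{w'(i)}$. Write $\lambda_i=|u_i|$ for its length and $d_i$ for its distance from $0$; both are constant on cycles of $w'$. Suppose that $\sigma_k<\sigma_{k+1}$. By \eqref{gaps} and Lemma \ref{generic}(a), some $i\le k$ has $w'(i)\le n-k$. By counting, some $i>k$ has $w'(i)>n-k$. Hence each of the families $(J_i)_{i\in I^+}$ and $(J_i)_{i\in I^-}$ covers $[-\sigma_n,\sigma_n]$. Since $\sum u_i=0$, the two families have the same total length $S\ge2\sigma_n$, and
\begin{equation}\label{gini}
\sum_{i<j}|u_i-u_j|=2S\,\#I^0+\sum_{i,j\in I^+}\max(\lambda_i,\lambda_j)+\sum_{i,j\in I^-}\max(\lambda_i,\lambda_j).
\end{equation}

If $i\in I^0$, then $g_i=4|\sigma_i|\le2S$. If $i\in I^\pm$ lies in the cycle $C$, then $g_i\le4d_i+|C|\lambda_i$, with strict inequality when $C$ is an arc and $0$ is interior to $J_i$. The covering property gives $2d_i\le\sum\lambda_j$, summed over $j\in I^\pm$ with $d_j<d_i$. So in \eqref{gini} the terms with $d_i\ne d_j$ dominate $\sum4d_i$, while the terms with $i,j$ in the same cycle equal $\sum|C|\lambda_i$. Thus $\Psi(\sigma)\ge0$.

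Suppose that $\Psi(\sigma)=0$, and call a cycle \emph{central} if $0\in J_i$ for its members $i$. Equality in the bounds above has three consequences. No central cycle lies in $I^0$; each of $I^+$ and $I^-$ contains at most one central cycle; and a central arc has $0$ as an endpoint of $J_i$. In particular, the number $z$ of zero entries of $\sigma$ is at most $2$.
\begin{itemize}
\item Let $z=0$, so $n=2m$ and $A$ vanishes on $P_m$. Any cycle of $w'$ inside $[1,m]$ is central and lies in $I^-$. So there is at most one, and it is a fixed point. Then $B$ has rank at most $1$ on $P_m$.
\item Let $z=1$, so $n=2m+1$ and $A(P_m,P_{m+1})=0$. The cycle through $m+1$ is central. So $w'$ has no cycle inside $[1,m]$, or no cycle inside $[m+2,n]$. Then both forms vanish on $P_m$, or both have rank $1$ on $P_{m+1}$.
\item Let $z=2$, so $n=2m$ and $A(P_{m-1},P_{m+1})=0$. The only cycle of $w'$ inside $[1,m+1]$ is an arc from $[1,m-1]$ to $m$ or $m+1$. The sum of $P_{m-1}$ and the radical of $B|_{P_{m+1}}$ is then an $m$-space on which $B$ vanishes and $A$ has rank at most $1$.
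\end{itemize}
Each case contradicts Lemma \ref{generic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
Fix a small $\eta_1>0$. By \eqref{integrand} and Lemma \ref{ineq}, the range $\tau_n-\tau_1>\eta_1\log X$ contributes $o(X^\kappa)$. In the remaining range, Theorem \ref{known}(b) gives $O(Y_2^D)$ choices for $B$. For the balanced height it also gives $O(Y_1^D)$ choices for $A$. For the weighted height, the number of choices for $A$ is a fixed function of $g$, which is integrable by Theorem \ref{known}(d). In either case the integrand is at most $X^\kappa$ times a fixed integrable function.
\end{proof}

\begin{corollary}\label{tight}
For each $\eps>0$ there is a $C$ such that the generic $\Gamma$-orbits not meeting $\cB_C$ have density at most $\eps$.
\end{corollary}

\begin{proof}
Take a pair of height less than $X$, and decompose it over $\R$ according to the roots $\theta$ of $f$. Rescale so that the block of $A$ at $\theta$ has norm $\rho/\max(Y_1^{-1},|\theta|Y_2^{-1})$, with $\rho$ chosen to preserve $\det A$. Then $\rho^n$ is the Mahler measure of $F(x/Y_1,y/Y_2)$, which is $O(1)$. So the pair is $G(\R)$-equivalent to one in $\cB_{C_0}$, for a fixed $C_0$.

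Each generic orbit therefore contributes $\gg1$ to the integral over $\Gamma\backslash G(\R)$ of the number of generic points in $g\cdot\cB_{2C_0}$. If the orbit misses $\cB_C$ and $C$ is large, this contribution comes from outside $\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{count}}

\noindent\textbf{Non-generic points in the main body.} For fixed $C$, only $o(X^\kappa)$ integral points of $\cB_C$ are not generic. To see this, let $p$ be large and fix $A\bmod p$. For a proportion $\gg1$ of $B\in V_d(\F_p)$, the polynomial $f$ is irreducible. For a proportion $\gg1$, it splits into distinct linear factors and $\delta\notin\F_p^\times\theta^\Z K^{\times2}$; indeed, at most half of the $2^{n-1}$ classes of given norm are excluded. A pair with the first property at one prime and the second at another is generic. The claim follows from Theorem \ref{known}(a), applied modulo a product of many primes.

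\medskip\noindent\textbf{A change of variables.} On $W_{a,d}$ we have $dA\,dB=J\,dg\,df$ for a constant $J\in\Q^\times$; compare \cite[Proposition 4.10]{SSS}. Indeed, outside $Z$ the map to $f$ is smooth and the stabilisers are finite. So the ratio of the two forms is a unit outside a set of codimension two. It is therefore a unit on $W_{a,d}$, and it is constant because $G\times G$ acts transitively.

\medskip\noindent\textbf{Averaging.} For $x=(A,B)$ write $x^\flat=(A/Y_1,B/Y_2)$. Let $\varphi$ be a continuous compactly supported function on real binary forms of nonzero discriminant. The group $G(\R)$ acts properly on pairs of nonzero discriminant, and the quotient is a finite cover of the space of such forms. So there is a $\Phi\in C_c(V(\R)^2)$ with $\int_{G(\R)}\Phi(g^{-1}\cdot x)\,dg=\varphi(F_x)$. Put $\phi=\prod_p\phi_p$. The weighted sum of $\varphi(F_{x^\flat})$ over generic orbits is then
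\[
\int_{\Gamma\backslash G(\R)}\ \sum_{x\text{ generic}}\Phi(g^{-1}\cdot x^\flat)\phi(x)\,dg.
\]
By Proposition \ref{cusp}, we may restrict $g$ to a large compact set, and there we may drop the word ``generic''. Theorem \ref{known}(a) evaluates the sum over $B$, uniformly in $g$. We treat the sum over $A$ by part (a) for the balanced height, and by part (d) for the weighted height. In both cases the result is
\[
\Vol(\Gamma\backslash G(\R))\int(1+\epsilon(A))(1+\epsilon(B))\,\Phi(x^\flat)\phi(x)\,dA\,dB+o(X^\kappa).
\]
Now change variables at each place. The constant $J$ disappears by the product formula, and $\Vol(\Gamma\backslash G(\R))\prod_p\Vol(G(\Z_p))=1$. This proves the theorem with $\varphi$ in place of a sharp cutoff.

To pass to the sharp cutoff, we need only bound the orbits for which $F_{x^\flat}$ is close to the discriminant locus. These have small density by Corollary \ref{tight} and \eqref{cone}, since $\Disc F$ does not vanish identically when $\det B=0$, or when $\det A=\det B=0$.\qed

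\section{Uniformity estimates and a square-free sieve}

In this section we prove Theorem \ref{tail}. Fix $\eps>0$, and let $\eta>0$ be small in terms of $n$, $a$ and $d$.

\subsection{Removing the exceptional forms and orbits}

\begin{lemma}\label{except}
There are $M\ge2|ad|$ and $k$ such that each of the following conditions holds with density at most $\eps$, both among forms and among generic orbits:
\begin{itemize}
\item[\rm(i)] $p^2\mid\Disc F$ for some $M<p\le X^\eta$;
\item[\rm(ii)] there is no $p\le M$ with $p\nmid ad$ for which $f\bmod p$ has two distinct irreducible factors;
\item[\rm(iii)] $p^k\mid\Disc F$ for some $p\le M$.
\end{itemize}
Moreover, for every $\eta'>0$, each of the following holds with density zero:
\begin{itemize}
\item[\rm(iv)] a form has at most $n-2$ distinct roots modulo some $p>X^{\eta'}$;
\item[\rm(v)] a generic orbit reduces into $Z$ modulo some $p>X^{\eta'}$.
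\end{itemize}
\end{lemma}

\begin{proof}
For forms, (i)--(iii) follow by counting in residue classes and Lemma \ref{codim}. Condition (iv) is handled by the geometric sieve for affine space \cite[Theorem 3.1]{Po}.

For orbits, Corollary \ref{tight} reduces us to counting points in a fixed $\cB_C$. There are $O(Y_1^D)$ choices of $A$. For each of them, Lemma \ref{codim} and Theorem \ref{known}(c) show that $O(Y_2^D/M)+o(Y_2^D)$ choices of $B$ satisfy (i). Conditions (ii) and (iii) are congruence conditions whose measures tend to zero as $M$, and then $k$, grow. So Theorem \ref{known}(a) applies to them. For (v), use Lemma \ref{codim} and Proposition \ref{sieve}. We take $\mathcal X=W_{a,d}$ for the balanced height. For the weighted height we take $\mathcal X=V_d$, once for each of the finitely many $A$.
\end{proof}

Take $\eta'=\eta$. Let $\mathcal E$ be the set of irreducible forms of height less than $X$ that satisfy none of (i)--(iv), but have $p^2\mid\Disc F$ for some $p>X^\eta$. Reducible forms have density zero. So it remains to show that $\mathcal E$ has density zero, and that the same holds for the generic orbits over $\mathcal E$ that do not satisfy (v). From now on, implied constants may depend on $M$, $k$ and $\eta$.

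For $F\in\mathcal E$, put $\vartheta=a\theta$ and $R=\Z[\vartheta]$. Let $S$ be the set of primes of $K$ above the primes $p\le M$. Let $\Sel_S(K)\subset K^\times/K^{\times2}$ be the group of classes with even valuation outside $S$.

\subsection{Passing to the maximal order}

\begin{proposition}\label{hecke}
We have $\sum_{F\in\mathcal E}\#\Sel_S(K)=o(X^\kappa)$.
\end{proposition}

\begin{proof}
Let $F\in\mathcal E$, and let $p>X^\eta$ satisfy $p^2\mid\Disc F$. Since (iv) fails, $f$ has exactly $n-1$ distinct roots modulo $p$. If $R$ were maximal at $p$, tame ramification would give $v_p(\Disc F)=1$. So $R$ is not maximal at $p$.

Let $\mathfrak D$ be the different of $K$. By Hecke's theorem \cite[Theorem 176]{He}, there is a $\beta_0\in K^\times$ such that $\beta_0\mathfrak D$ is the square of an ideal. For each class $\beta\in\beta_0\Sel_S(K)$, choose a fractional $\mathcal O_K$-ideal $I$ such that $\beta I^2\mathfrak D$ is a product of distinct primes of $S$. The forms
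\[
A'(x,y)=\Tr(\beta xy),\qquad B'(x,y)=\Tr(\beta\vartheta xy)
\]
are integral on $I$. Their determinants $(a',d')$ lie in a finite set depending only on $a$, $d$ and $M$, and the pair has height $O(X)$. The orbit of $(A',B')$ determines $F$ and the class $\beta$. The operator $\vartheta$ is not cyclic on $I/pI$. Otherwise $I\otimes\Z_p$ would be free over $R\otimes\Z_p$ by Nakayama's lemma, and its ring of multipliers would not be maximal. Hence $(A',B')$ reduces into $Z$ modulo $p$.

We claim that at least half of these orbits are generic. Two non-generic classes $\beta$ differ by some $c\vartheta^j\in\Sel_S(K)$, with $c$ squarefree and $j\in\{0,1\}$. The element $\vartheta$ is an $S$-unit. Modulo any prime $q>M$, the polynomial $f$ has a simple root, since (i) and (iv) fail. So $K$ has an unramified prime above $q$, and therefore $q\nmid c$. Thus at most $2^{\pi(M)+2}$ classes are not generic. On the other hand, $\#S\ge\pi(M)+1$, since (ii) fails. As $\Sel_S(K)$ contains the $S$-units modulo squares,
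\[
\#\Sel_S(K)\ge2^{r_1+r_2+\#S}\ge2^{\pi(M)+3}.
\]
This proves the claim. The proposition now follows from Lemma \ref{except}(v), applied to each $W_{a',d'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
Proposition \ref{hecke} shows that $\mathcal E$ has density zero. It now suffices to show that each $F\in\mathcal E$ carries $O(\#\Sel_S(K))$ orbits that do not satisfy (v). Such an orbit is determined, up to two choices, by its class $\delta$ and an $R$-lattice $L\subset K$. We consider three kinds of prime.

If $p>M$ and $p^2\nmid\Disc F$, then $R_p$ is maximal and $A$ is unimodular at $p$. By Lemma \ref{param}(b), the class $\delta$ has even valuation above $p$, and it determines $L_p$. Only $O(1)$ primes $p>M$ have $p^2\mid\Disc F$, since they all exceed $X^\eta$. So there are $O(\#\Sel_S(K))$ choices of $\delta$. Fix one.

If $p>M$ and $p^2\mid\Disc F$, then $T$ is cyclic modulo $p$. So $L_p=xR_p$ with $\delta x^2\in R_p^\times$. Two such lattices differ by a $2$-torsion element of the finite group $\mathcal O_{K,p}^\times/R_p^\times$. There are at most $\#(\mathcal O_{K,p}^\times/\mathcal O_{K,p}^{\times2})\le2^n$ such elements.

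If $p\le M$, then $R_p$ has bounded index in $\mathcal O_{K,p}$, since (iii) fails. So $L_p$ has bounded index in the ideal $\mathcal O_KL_p$. On this ideal, $A$ has bounded denominator and its determinant has bounded valuation. This leaves $O(1)$ choices for the ideal, and hence for $L_p$.
\end{proof}

Corollary \ref{corSSS} follows. Doubling the Gram matrices of the pairs of ternary forms in \cite{SSS} gives points of $W_{2a,-2d}(\Z)$ of comparable height. The irreducible pairs that are neither distinguished nor $\Delta$-distinguished become generic points. So Theorem \ref{tail} supplies the hypothesis of \cite[Remark 5.5]{SSS} for these orbits. The two special orbits over each maximal form are counted exactly in that paper.

\section{Average $2$-torsion in class groups}

\subsection{Evaluating the local masses}

Let $f=(f_v)$, where $f_\infty\in U(\R)$ has $r_1$ real roots and each $f_p\in U(\Z_p)$ is maximal. Suppose that the number $\omega(f)$ of evenly ramified primes is finite. Let $g(f)$ be the number of pairs $(c,j)$ for which $c\theta^j$ is totally positive and $K_p(\sqrt{c\theta^j})/K_p$ is unramified for all $p$. Put
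\[
\Mass(f)=\sum_{a=\pm1}\ \sum_{i,j\in\{0,1\}}\ \prod_vm_v^{ij}(f_v),
\]
where the local masses are taken on $W_{a,a\nu}$.

\begin{proposition}\label{mass}
We have $\Mass(f)=2^{r_1+r_2}g(f)+2^{2+\omega(f)}$.
\end{proposition}

\begin{proof}
Let $E_p$ be the unit group of $\Z_p[\theta]$ modulo squares, and let $E_\infty=K_\infty^\times/K_\infty^{\times2}$. The ratio $\#E_v/\#\mu_2(K_v)$ is $2^{-r_2}$ at infinity, $2^n$ at $2$, and $1$ at odd primes. By Lemma \ref{param},
\[
m_v^{ij}=\frac2{\#\mu_2(K_v)}\sum_{\substack{\delta\in E_v\\ \Nm\delta\equiv(-1)^Da}}\epsilon_v(A_\delta)^i\epsilon_v(A_{\delta\theta})^j.
\]
At odd primes the Hasse invariants are trivial. Let $\mathcal L$ consist of $2$, $\infty$ and the evenly ramified primes. For $p\notin\mathcal L$, the norm maps $E_p$ onto $\Z_p^\times/\Z_p^{\times2}$, so $m_p^{ij}=1$.

Let $E=\prod_{v\in\mathcal L}E_v$, and let $(\ ,\ )$ be the product of the Hilbert symbols of the algebras $K_v$ with $v\in\mathcal L$. The $2^{\#\mathcal L}$ squarefree integers $c$ supported on $\mathcal L$ form their own orthogonal complement in $\prod_{v\in\mathcal L}\Q_v^\times/\Q_v^{\times2}$. So for $\delta\in E$, the mean of $(c,\delta)$ over these $c$ is $1$ if $\Nm\delta$ is the image of $+1$ or $-1$, and is $0$ otherwise.

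Next we replace Hasse invariants by Weil indices \cite{We}. For a real form, and for a unimodular $\Z_2$-lattice $L$, suitable additive characters give
\[
\gamma_\infty(A)=e^{\pi i\,\mathrm{sig}(A)/4},\qquad\gamma_2(A)=2^{-n/2}\sum_{x\in L/2L}i^{-A(x,x)}.
\]
The ratio $\gamma_v/\epsilon_v$ depends only on the dimension and determinant. Testing on $\langle\pm1,1,\dots,1\rangle$ shows that $\gamma_\infty\gamma_2=\epsilon_\infty\epsilon_2$ when the two determinants are both $1$ or both $-1$. Put $q(\delta)=\gamma_\infty(A_\delta)\gamma_2(A_\delta)$. Writing $\E$ for the mean over $\delta\in E$, we obtain
\begin{equation}\label{poisson}
\Mass(f)=2^{r_1+r_2}\sum_c\E\Bigl[(c,\delta)\bigl(1+q(\delta)\bigr)\bigl(1+\overline{q(\delta\theta)}\bigr)\Bigr].
\end{equation}

We have $q(1)=q(\theta)=1$, and $q(c)=1$ whenever $c\in E$. Indeed, in each case the forms at $2$ and at $\infty$ are localisations of a single unimodular form over $\Z$:
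\begin{itemize}
\item by Euler's formula, $A_1$ is equivalent to the antidiagonal form with entries $1$;
\item $A_\theta$ is the sum of the antidiagonal form of rank $n-1$ and a line, which is fixed by the determinant;
\item $A_c=cA_1$ is equivalent to $A_1$ if $n$ is even, while $c=\pm1$ if $n$ is odd.
\end{itemize}
Weil's formula relating the index to the Hilbert symbol, applied in each factor of $K_v$, now gives
\[
q(\delta\delta')=q(\delta)q(\delta')(\delta,\delta').
\]

Expand \eqref{poisson} into four terms. Two of them are $\E(c,\delta)$ and $\E(c\theta,\delta)$. By local class field theory, these equal $1$ if $c$, respectively $c\theta$, is counted by $g(f)$, and equal $0$ otherwise. They contribute $2^{r_1+r_2}g(f)$.

The other two terms are $\E[(c,\delta)q(\delta)]$ and its conjugate, since $(c,\theta)=1$ by reciprocity. The function $q$ is unchanged when $\delta$ is multiplied by a unit congruent to $1$ modulo $4$ at the finite places. So this term vanishes if $c$ has odd valuation at some prime of $K_v$. For the $2^{1+\omega(f)}$ remaining values of $c$, it equals $\E[q(c\delta)]=\E[q(\delta)]$.

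At infinity, the signs of $A_\delta$ at the real roots are independent, so $\E\gamma_\infty=2^{-r_1/2}$. At $2$, the character $\psi(y)=i^{-\Tr(y/f'(\theta))}$ of $R=\Z_2[\theta]$ has conductor $4R$. The mean of $\psi(\delta x^2)$ over $\delta\in R^\times$ vanishes if $v(x^2)\le v(4)-2$ at some prime of $R$, that is, if $x\notin2R$. Hence $\E\gamma_2=2^{-n/2}$, and so $\E q=2^{-r_1-r_2}$. These two terms therefore contribute $2\cdot2^{1+\omega(f)}$.
\end{proof}

\subsection{Proofs of Theorems \ref{cubic}, \ref{odd} and \ref{main}}

Let $\Sigma$ be an acceptable family. By the part of Theorem \ref{tail} concerning forms, the number of its members of height less than $X$ is asymptotic to $\Vol(\Sigma_{\infty,X})\prod_p\Vol(\Sigma_p)$. Our assumption on $r_1$ makes this $\asymp X^\kappa$.

Apply Theorem \ref{count} with $\phi_p$ the indicator function of $\Sigma_p$ for $p\le M$, and $\phi_p=1$ for $p>M$. For large $p>M$, the local factor is $\Vol(W_{a,d}(\Z_p))/\Vol(G(\Z_p))=1+O(p^{-2})$. Let $M\to\infty$, using Theorem \ref{tail}. We find that the average number of generic elements of $\Sel(K)$ is the limit of the mean of $\Mass(f)$ over $\Sigma_{\infty,X}\times\prod_p\Sigma_p$. By Proposition \ref{mass}, this equals
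\begin{equation}\label{genavg}
2^{r_1+r_2}\sum_{c,\,j}\prod_v\fd_v(c\theta^j)+4\prod_p(1+\rho_p).
\end{equation}

The non-generic elements of $\Sel(K)$ are the $c\theta^j$ with $c$ a signed product of evenly ramified primes. These $2^{2+\omega(f)}$ classes are distinct unless $K$ has a quadratic subfield or $\theta\in\Q^\times K^{\times2}$. The first is impossible if $f$ has factorisation type $(1,n-1)$ modulo some prime. The second is impossible if $f$ has simple roots of both quadratic characters modulo some odd prime. So the exceptions have density zero.

For even $n$ we also need the bound $\sum_f4^{\omega(f)}\ll X^\kappa$, which follows from a device of van der Corput. The evenly ramified primes divide $\Disc f$. So for a suitable constant $C$, the product $q$ of the smallest $\lfloor\omega(f)/C\rfloor$ of them is at most $X^{1/2}$. Modulo each prime $p\mid q$, the polynomial $f$ is a square, and this has probability at most $2p^{-n/2}$. Hence
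\[
\sum_f4^{\omega(f)}\ll X^\kappa\sum_qO(1)^{\#\{p\mid q\}}q^{-2}\ll X^\kappa.
\]
By Cauchy--Schwarz, sets of small density contribute little to $\sum_f2^{\omega(f)}$. By Theorem \ref{tail}, this applies to the set of $f$ with a large evenly ramified prime. So the average number of non-generic elements is $4\prod_p(1+\rho_p)$. Adding this to \eqref{genavg} and using \eqref{sel} proves Theorem \ref{main}.

Now let $n$ be odd. Replacing $\theta$ by $-\theta$ preserves both heights, so we may take $\nu=1$. All $\rho_p$ vanish, and neither $-1$ nor $-\theta$ is totally positive. So the first term of Theorem \ref{main} is $1+\fd_\infty(\theta)\fd_2(\theta)$. Theorem \ref{odd} now follows from Lemma \ref{d2}.

For $n=3$ we have $\fd_2(\theta)=3/14$, and $\fd_\infty=1$ for complex fields. A totally real $f$ has positive roots if and only if $a_1<0<a_2$. For the balanced height this has probability $1/4$. For the weighted height, the totally real region is asymptotically $4a_2<a_1^2$. It has area $13X^3/6$, and the part with $a_1<0<a_2$ has area $X^3/12$. So $\fd_\infty=1/26$, and Theorem \ref{cubic} follows.\qed

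\appendix
\section{The local density at $2$}

\begin{lemma}\label{d2}
Let $n=2m+1$ and $\nu=1$, and let $\Sigma_2$ be the set of all maximal polynomials. Then
\[
\fd_2(\theta)=\frac{7(2^n+1)}{3\cdot2^m(6\cdot8^m+1)}.
\]
\end{lemma}

\begin{proof}
By Dedekind's criterion, $f$ is not maximal if and only if $f\in(2,g)^2$ for some monic $g$ that is irreducible modulo $2$. Necessarily $g\not\equiv x$. Let $h\in\F_2[x]$ be squarefree of degree $k$ and prime to $x$. If $k>m$, then $f\notin(2,h)^2$. If $k\le m$, then $x,\dots,x^{n-1}$ span $\Z_2[x]/(2,h)^2$, which has order $8^k$. So $f\in(2,h)^2$ with probability $8^{-k}$. Summing the M\"obius function over such $h$ gives $\sum_h\mu(h)z^{\deg h}=(1-2z)/(1-z)$. Hence the maximal $f$ have measure
\[
1-\sum_{k=1}^m8^{-k}=\frac{6+8^{-m}}7.
\]

The extension $K_2(\sqrt\theta)/K_2$ is unramified if and only if $\theta$ is a square modulo $4$. In that case the Frobenius map of $\F_2[x]/(f)$ is surjective, so $f$ is separable modulo $2$. For such $f$, the squares of units modulo $4$ are the Teichm\"uller representatives. So each separable reduction that is prime to $x$ has exactly one suitable lift modulo $4$, and this lift has constant term $-1$. There are $(2^n+1)/3$ such reductions, so these $f$ have measure $4^{1-n}(2^n+1)/3$. Dividing by the measure of the maximal $f$ gives the lemma.
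\end{proof}

\end{document}
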